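\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\title[Sobolev extension domains]{Self-improvement and a characterization\\ of Sobolev extension domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the $W^{1,p}$-extension domains in $\R^n$ for $1<p<n$, with no a priori assumption on the domain. They are the domains in which the Sobolev embedding holds and the Poincar\'e inequality holds on all balls outside a family of dimension less than $n-p$. As a consequence, every $W^{1,p}$-extension domain is a $W^{1,q}$-extension domain for all $q$ slightly larger than $p$. The criterion becomes purely geometric for bounded Gromov hyperbolic domains and, apart from countably many exponents, for John domains.
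\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e inequalities, Hardy inequalities and uniform fatness are all open-ended in the exponent \cite{KeZ,KoZ,Lewis}. Eriksson-Bique, Lehrb\"ack and V\"ah\"akangas \cite{ELV} proved the same for weighted pointwise Hardy inequalities. They used it to turn a pointwise estimate into an integral one at an exponent where the maximal function theorem fails. Here a mechanism of that kind is applied to the problem of describing Sobolev extension domains. A domain $\Omega\subset\R^n$ is a \emph{$W^{1,p}$-extension domain} if every $u\in W^{1,p}(\Omega)$ is the restriction of some $U\in W^{1,p}(\R^n)$ with $\|U\|_{W^{1,p}(\R^n)}\le C_{\mathrm E}\|u\|_{W^{1,p}(\Omega)}$, where $C_{\mathrm E}$ does not depend on $u$.

The main result is Theorem~\ref{t.main}. It states that, for $1<p<n$, an arbitrary domain is a $W^{1,p}$-extension domain if and only if it satisfies two conditions. The first is the Sobolev embedding
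\begin{equation}\label{e.sob}
\|u\|_{L^{p^*}(\Omega)}\le C_{\mathrm S}\|u\|_{W^{1,p}(\Omega)}\quad\text{for all }u\in W^{1,p}(\Omega),\qquad p^*=\frac{np}{n-p}.
\end{equation}
The second is that the local Poincar\'e inequality
\begin{equation}\label{e.poinc}
\inf_{c\in\R}\int_{\Omega\cap B(y,\rho)}|u-c|^p\,dx\le K\rho^p\int_{\Omega\cap B(y,K\rho)}|\nabla u|^p\,dx
\end{equation}
holds \emph{outside dimension $d$} for some $d<n-p$. This means that for every $0<\delta<1$ there is $K$ such that, within any ball of radius $r\le1$, the points $y$ at which \eqref{e.poinc} fails with $\rho=\delta r$ can be covered by $C\delta^{-d}$ balls of radius $\delta r$. The constant $C$ is independent of $\delta$. Informally, the first condition excludes small parts that are weakly attached to the rest of the domain. The second limits the size of the set along which different parts come close without being well connected.

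Uniform domains are extension domains by the theorem of Jones \cite{Jones}. Geometric characterizations are known for bounded simply connected planar domains: see \cite{GLV,Jones} for $p=2$, Buckley and Koskela \cite{BK2} and Shvartsman \cite{Sh2} for $p>2$, and Koskela, Rajala and Zhang \cite{KRZ} for $1<p<2$. For general domains, Koskela \cite{K1} related extension to the Morrey embedding when $p>n$. Haj\l asz, Koskela and Tuominen \cite{HKT1,HKT2} showed that extension is equivalent to measure density together with the equality of $W^{1,p}(\Omega)$ and the Haj\l asz space of $\Omega$. Our theorem determines when that equality holds. For $p<n$, necessary conditions were found by Garc\'ia-Bravo, Rajala and Takanen \cite{GRT1,GRT2}. Closest to the present work is their result that the two-sided boundary points of an extension domain have Hausdorff dimension less than $n-p$. The condition used here is uniform over scales and counts weak connections as well as missing ones, and this makes a converse possible.

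There are three applications. Theorem~\ref{t.improve} shows that every $W^{1,p}$-extension domain with $1<p<n$ is a $W^{1,q}$-extension domain for $p\le q<p+\eps$. This was known for $p\ge n$ \cite{K1} and for bounded simply connected planar domains \cite{KRZ}, but to our knowledge not in general. Theorem~\ref{t.john} describes the extension exponents of any John domain, up to a countable set, by the Hausdorff content of separating sets. Theorem~\ref{t.hyp} treats bounded Gromov hyperbolic domains, which include the bounded quasiconformal images of a ball. Such a domain is a $W^{1,p}$-extension domain exactly when it is a John domain and is quasiconvex outside some dimension $d<n-p$. This is a counterpart, in every dimension, of the planar characterization in \cite{KRZ}. For arbitrary domains the two conditions remain analytic, and the case $p=1$ is not treated.

Section~\ref{s.notation} reduces extension to a bound for a sharp maximal function. In Section~\ref{s.self} we show that the weak type form of this bound improves itself. The gain comes from averaging Lipschitz truncations over many levels. This idea is due to Keith and Zhong \cite{KeZ}, and versions of it drive \cite{ELV,KLVZ}. Those papers assume a Poincar\'e inequality, whereas here only the global weak type estimate is assumed. Section~\ref{s.max} derives a maximum principle from \eqref{e.sob}. The necessity of the dimension bound is proved in Section~\ref{s.poinc}, and its sufficiency in Section~\ref{s.char}. The latter argument is modelled on Hardy inequalities for complements of Assouad dimension less than $n-p$ \cite{KoZ,Le}. The applications are in Section~\ref{s.appl}.

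\section{Notation and auxiliary results}\label{s.notation}

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is a domain. Balls are open, $\Omega(x,r)=\Omega\cap B(x,r)$, and $|E|$ is the Lebesgue measure of $E$. We write $u_E=\fint_Eu\,dx$ and
\[
g_u=|u|+|\nabla u|,\qquad \|u\|_{W^{1,p}(\Omega)}=\|g_u\|_{L^p(\Omega)}.
\]
The Hardy--Littlewood maximal operator $M$ acts on functions extended by zero outside $\Omega$. The positive constants $C$ and $c$ may change from line to line.

The domain satisfies the \emph{measure density condition} if there is $c_0>0$ such that
\begin{equation}\label{e.density}
|\Omega(x,r)|\ge c_0r^n\qquad\text{for all }x\in\Omega\text{ and }0<r\le1.
\end{equation}
If $u$ is integrable on bounded subsets of $\Omega$ and $x\in\Omega$, let
\[
\cN u(x)=|u(x)|+\sup_{0<r\le1}\frac1r\fint_{\Omega(x,r)}|u-u_{\Omega(x,r)}|\,dy.
\]
The operator $\cN$ is sublinear. A measurable function $h\ge0$ is a \emph{majorant} of $u$ if
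\[
|u(x)|\le h(x)\quad\text{and}\quad |u(x)-u(y)|\le|x-y|\bigl(h(x)+h(y)\bigr)
\]
for all $x,y\in\Omega$ outside a null set.

\begin{lemma}\label{l.basic}
Assume \eqref{e.density}. The following hold with $C=C(n,c_0)$.
\begin{itemize}
\item[(a)] The function $C\cN u$ is a majorant of $u$.
\item[(b)] If $h$ is a majorant of $u$, then $\cN u\le CMh$ almost everywhere.
\item[(c)] If $u\in W^{1,p}(\Omega)$, then $g_u\le C\cN u$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x,y$ be Lebesgue points of $u$ and $\rho=|x-y|$. If $\rho>1/2$, the estimate in (a) follows from $|u|\le\cN u$. Otherwise, telescope the averages over $\Omega(x,2^{1-j}\rho)$ and $\Omega(y,2^{-j}\rho)$, $j\ge0$, using \eqref{e.density} and $\Omega(y,\rho)\subset\Omega(x,2\rho)$. For (b), average the inequality defining a majorant in both variables. Part (c) holds at each point where $u$ is differentiable in the $L^1$-sense.
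\end{proof}

We use the following extension theorem from \cite{HKT1,HKT2}; see also \cite{Sh1}. If $1<p<\infty$ and \eqref{e.density} holds, then every function with a majorant $h\in L^p(\Omega)$ has an extension $U\in W^{1,p}(\R^n)$ with $\|U\|_{W^{1,p}(\R^n)}\le C\|h\|_{L^p(\Omega)}$. The extension is given by a linear operator.

\begin{lemma}\label{l.ext}
Let $1<p<\infty$ and assume \eqref{e.density}. Then $\Omega$ is a $W^{1,p}$-extension domain if and only if
\begin{equation}\label{e.strong}
\int_\Omega(\cN u)^p\,dx\le C\int_\Omega g_u^p\,dx\qquad\text{for all }u\in W^{1,p}(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
If $U$ extends $u$, then \eqref{e.density} and the Poincar\'e inequality in balls give $\cN u\le|u|+CM|\nabla U|$, and \eqref{e.strong} follows. The converse follows from Lemma~\ref{l.basic}(a) and the theorem just quoted.
\end{proof}

\section{Self-improvement of a weak type inequality}\label{s.self}

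The next theorem is used in both directions of the characterization.

\begin{theorem}\label{t.self}
Let $1<p<\infty$ and assume \eqref{e.density}. Suppose that
\begin{equation}\label{e.weak}
t^p\,|\{x\in\Omega:\cN u(x)>t\}|\le C_{\mathrm W}\int_\Omega g_u^p\,dx
\end{equation}
for all $u\in W^{1,p}(\Omega)$ and $t>0$. Then there are $0<\eps<1$ and $C$, depending only on $n$, $p$, $c_0$ and $C_{\mathrm W}$, such that
\begin{equation}\label{e.phi}
\int_\Omega\Phi_t(\cN u)\,dx\le C\int_\Omega\Phi_t(g_u)\,dx,
\qquad \Phi_t(\tau)=\tau^p\min\Bigl\{\frac\tau t,\frac t\tau\Bigr\}^{\eps},
\end{equation}
for all such $u$ and $t$. Moreover, \eqref{e.strong} holds.
\end{theorem}

\begin{proof}
Write $h=\cN u$ and $g=g_u$. For $k\in\Z$ let
\[
E_k=\{x\in\Omega:h(x)>2^k\},\qquad a_k=2^{kp}|E_k|,\qquad b_k=\int_{E_k\setminus E_{k+1}}g^p\,dx.
\]
By \eqref{e.weak}, the sequence $(a_k)$ is bounded and $h$ is finite almost everywhere. Let $N$ be a large integer. Until $N$ is fixed, all constants are independent of it.

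\smallskip
\textbf{Step 1: Truncation from both sides.}
Lemma~\ref{l.basic}(a) and McShane's theorem give, for every $j\in\Z$, a $C2^j$-Lipschitz function $u_j$ such that $|u_j|\le2^j$ and $u_j=u$ almost everywhere in $\Omega\setminus E_j$. By the locality of the gradient,
\begin{equation}\label{e.uj}
g_{u_j}\le g\mathbf 1_{\Omega\setminus E_j}+C2^j\mathbf 1_{E_j}\qquad\text{almost everywhere.}
\end{equation}
Also, $Ch\mathbf 1_{E_j}$ is a majorant of $u-u_j$. Indeed, this difference vanishes outside $E_j$, and $h(y)\le2^j<h(x)$ whenever $x\in E_j$ and $y\notin E_j$.

Fix $k\in\Z$ and define
\[
u^{\mathrm{lo}}=\frac1N\sum_{i=N+1}^{2N}u_{k-i},\qquad
u^{\mathrm{hi}}=\frac1N\sum_{i=N+1}^{2N}u_{k+i},\qquad v=u^{\mathrm{hi}}-u^{\mathrm{lo}}.
\]
The function $v$ is bounded and Lipschitz, and it vanishes almost everywhere in $\Omega\setminus E_{k-2N}$. Since $|E_{k-2N}|<\infty$, we have $v\in W^{1,p}(\Omega)$. By \eqref{e.uj},
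\[
g_v\le2g\mathbf 1_{E_{k-2N}\setminus E_{k+2N}}+\frac CN\sum_{|i|\le2N}2^{k+i}\mathbf 1_{E_{k+i}}.
\]
At each point the sum is at most twice its largest term. Therefore
\begin{equation}\label{e.v}
\int_\Omega g_v^p\,dx\le C\sum_{|i|\le2N}b_{k+i}+\frac C{N^p}\sum_{|i|\le2N}a_{k+i}.
\end{equation}

\smallskip
\textbf{Step 2: A recursive inequality.}
Since $u=u^{\mathrm{lo}}+v+(u-u^{\mathrm{hi}})$, Lemma~\ref{l.basic}(b) gives
\[
h\le C2^{k-N}+\cN v+CM(h\mathbf 1_{E_{k+N}})\qquad\text{almost everywhere.}
\]
For large $N$ the first term is at most $2^k/3$. We apply \eqref{e.weak} to the second term and the weak type $(1,1)$ inequality to the third, and obtain
\[
a_k\le C\int_\Omega g_v^p\,dx+C2^{k(p-1)}\int_{E_{k+N}}h\,dx.
\]
Together with \eqref{e.v}, this gives
\begin{equation}\label{e.rec}
a_k\le C\sum_{|i|\le2N}b_{k+i}+\frac C{N^p}\sum_{|i|\le2N}a_{k+i}+C\sum_{i\ge N}2^{-i(p-1)}a_{k+i}.
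\end{equation}

\smallskip
\textbf{Step 3: Absorption.}
Let $\eps=1/N$, with $N$ so large that $\eps\le(p-1)/2$. Put $w(\tau)=\min\{\tau/t,t/\tau\}^\eps$ and $w_k=w(2^k)$. Then $w_k\le2^{\eps|i|}w_{k+i}$, and $S=\sum_kw_ka_k$ is finite because $(a_k)$ is bounded. Multiplying \eqref{e.rec} by $w_k$ and summing yields
\[
S\le CN\sum_kw_kb_k+C\bigl(N^{1-p}+2^{-N(p-1)/2}\bigr)S.
\]
Fix $N$ so that the last term is at most $S/2$. It follows that
\[
I:=\int_\Omega h^pw(h)\,dx\le CS\le C\int_\Omega g^pw(h)\,dx,\qquad I<\infty.
\]
The set where $g\le\eta h$ contributes at most $C\eta^pI$ to the right-hand side, and this is absorbed for a small fixed $\eta$. Almost everywhere else $\eta h<g\le Ch$ by Lemma~\ref{l.basic}(c), so that $w(h)\le Cw(g)$. This proves \eqref{e.phi}. Finally, $\int_0^\infty\Phi_t(\tau)\,dt/t=2\tau^p/\eps$, so integrating \eqref{e.phi} gives \eqref{e.strong}.
\end{proof}

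\section{Sobolev embeddings and a maximum principle}\label{s.max}

In this section $1<p<n$ and $\Omega$ satisfies \eqref{e.sob}. All constants depend only on $n$, $p$ and $C_{\mathrm S}$. The first lemma is proved by a De Giorgi type iteration. Its measure density statement is known from \cite{HKT1}.

\begin{lemma}\label{l.small}
There is $a>0$ with the following properties. Let $x\in\Omega$ and $0<r\le1$. Then $|\Omega(x,r)|\ge3ar^n$, and
\begin{equation}\label{e.small}
\int_{\Omega(x,r/2)}f^p\,dy\le Cr^p\int_{\Omega(x,r)}|\nabla f|^p\,dy
\end{equation}
for every non-negative $f\in W^{1,p}(\Omega(x,r))$ with $|\{f>0\}|\le ar^n$.
\end{lemma}

\begin{proof}
Applying \eqref{e.sob} after multiplication by a cut-off function, we get
\begin{equation}\label{e.cut}
\Bigl(\int_{\Omega(x,\rho)}|v|^{p^*}dy\Bigr)^{p/p^*}\le C\int_{\Omega(x,\rho')}\Bigl(|\nabla v|^p+\frac{|v|^p}{(\rho'-\rho)^p}\Bigr)dy
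\end{equation}
for $0<\rho<\rho'\le r$ and $v\in W^{1,p}(\Omega(x,r))$. This inequality is invariant under dilations and is the only property of $\Omega$ used below, so we may take $r=1$. By homogeneity, \eqref{e.small} follows if we bound its left-hand side by a constant whenever $\int|\nabla f|^p\,dy\le a$.

For $k\ge0$ let $\rho_k=\frac12+\frac1{k+2}$ and $m_k=|\Omega(x,\rho_k)\cap\{f>2^k\}|$. Inequality \eqref{e.cut} for $v=\min\{(2^{-k}f-1)_+,1\}$ gives
\[
m_{k+1}\le C\bigl(2^{-kp}a+(k+1)^{2p}m_k\bigr)^{p^*/p}.
\]
Let $\sigma=(p+p^*)/2$. We have $m_0\le a$. If $m_k\le a2^{-k\sigma}$, then
\[
m_{k+1}\le Ca^{p^*/p}(k+1)^{2p^*}2^{-kp^*}\le a2^{-(k+1)\sigma},
\]
provided $a$ is small enough, independently of $k$. Since $\sigma>p$, summing over the level sets proves \eqref{e.small}.

The function $f=1$ violates \eqref{e.small}, so $|\Omega(x,r)|>ar^n$. It remains to replace $a$ by $a/3$.
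\end{proof}

We keep this constant $a$. For $x\in\Omega$, $0<r\le1$ and $u\in W^{1,p}(\Omega(x,r))$, define
\[
\overline u(x,r)=\inf\bigl\{t:|\Omega(x,r)\cap\{u>t\}|\le ar^n\bigr\},\qquad
\underline u(x,r)=-\overline{(-u)}(x,r).
\]
Within $\Omega(x,r)$, the sets $\{u>\overline u\}$ and $\{u<\underline u\}$ have measure at most $ar^n$, while $\{u\ge\overline u\}$ and $\{u\le\underline u\}$ have measure at least $ar^n$. Since $|\Omega(x,r)|\ge 3ar^n$, we have $\underline u\le\overline u$. Write
\begin{gather*}
J_u(x,r)=\overline u(x,r)-\underline u(x,r),\qquad
e_u(x,r)=\Bigl(r^{p-n}\int_{\Omega(x,r)}|\nabla u|^p\,dy\Bigr)^{1/p},\\
\osc_u(x,r)=\inf_{c\in\R}\Bigl(r^{-n}\int_{\Omega(x,r)}|u-c|^p\,dy\Bigr)^{1/p}.
\end{gather*}
For every $c\in\R$, either $\overline u-c\ge J_u/2$ or $c-\underline u\ge J_u/2$. Thus
\begin{equation}\label{e.far}
\bigl|\Omega(x,r)\cap\{|u-c|\ge J_u(x,r)/2\}\bigr|\ge ar^n.
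\end{equation}

\begin{lemma}\label{l.max}
Let $x$, $r$ and $u$ be as above. Then
\begin{equation}\label{e.compare}
J_u(x,r)\le C\osc_u(x,r),\qquad \osc_u(x,r/2)\le C\bigl(J_u(x,r)+e_u(x,r)\bigr).
\end{equation}
If $y\in\Omega$ and $B(y,\rho)\subset B(x,r/2)$, then
\begin{align}
\overline u(y,\rho)&\le\overline u(x,r)+C(r/\rho)^{n/p}e_u(x,r),\label{e.max}\\
J_u(y,\rho)&\le J_u(x,r)+C(r/\rho)^{n/p}e_u(x,r).\label{e.J}
\end{align}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{e.far}. The second follows from \eqref{e.small}, applied to $f=(u-\overline u(x,r))_+$ and to $(\underline u(x,r)-u)_+$. We have $f\ge\overline u(y,\rho)-\overline u(x,r)$ on a subset of $\Omega(x,r/2)$ of measure at least $a\rho^n$, so \eqref{e.small} also gives \eqref{e.max}. Adding \eqref{e.max} for $u$ and for $-u$ gives \eqref{e.J}.
\end{proof}

The coefficient of $J_u(x,r)$ in \eqref{e.J} is exactly one. This allows the inequality to be iterated through any number of scales at which the Poincar\'e inequality fails.

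\section{Poincar\'e inequalities outside a small family of balls}\label{s.poinc}

\begin{definition}
Let $y\in\Omega$ and $K\ge1$. The ball $B(y,\rho)$ is a \emph{$(p,K)$-Poincar\'e ball} if \eqref{e.poinc} holds for every $u\in W^{1,p}(\Omega(y,K\rho))$.
\end{definition}

\begin{definition}\label{d.outside}
Let $d\ge0$. The $p$-Poincar\'e inequality holds in $\Omega$ \emph{outside dimension $d$} if there is $C_0$ with the following property. For every $0<\delta<1$ there is $K\ge1$ such that, for all $x\in\Omega$ and $0<r\le1$, the set
\begin{equation}\label{e.badset}
\{y\in\Omega(x,r): B(y,\delta r)\text{ is not a $(p,K)$-Poincar\'e ball}\}
\end{equation}
can be covered by at most $C_0\delta^{-d}$ balls of radius $\delta r$.
\end{definition}

It is enough to check this for $\delta\le1/4$. In the next proof, each exceptional ball supplies its own test function. The point is to merge these into one bounded function that oscillates on a fixed proportion of the balls.

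\begin{lemma}\label{l.nec}
Let $1<p<n$ and let $\Omega$ be a $W^{1,p}$-extension domain. Then \eqref{e.sob} holds, and the $p$-Poincar\'e inequality holds outside dimension $d$ for some $d=d(n,p,C_{\mathrm E})<n-p$.
\end{lemma}

\begin{proof}
The Sobolev embedding in $\R^n$ gives \eqref{e.sob}. Hence the results of Section~\ref{s.max} apply, and \eqref{e.density} holds. By Lemma~\ref{l.ext} and Theorem~\ref{t.self}, inequality \eqref{e.phi} holds with some $\eps=\eps(n,p,C_{\mathrm E})>0$.

Fix $\delta\le1/4$, $x\in\Omega$ and $0<r\le1$. Put $\rho=\delta r$ and $K=K_0\delta^{-np}$, where $K_0\ge1$ is chosen below. Let $y_1,\dots,y_m$ be a maximal $2\rho$-separated subset of the set \eqref{e.badset}. Then $m\le C\delta^{-n}$ and $B(x,2r)\subset B(y_j,K\rho)$ for every $j$. We prove that
\begin{equation}\label{e.count}
m\le C\delta^{p-n+\eps}+C,
\end{equation}
with $C$ independent of $\delta$, $x$ and $r$. This gives the lemma with $d=\max\{n-p-\eps,0\}$.

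\smallskip
\textbf{Step 1: A test function for each ball.}
For every $j$ there is $u_j\in W^{1,p}(\Omega(y_j,K\rho))$ such that
\[
\osc_{u_j}(y_j,\rho)=1,\qquad \int_{\Omega(y_j,K\rho)}|\nabla u_j|^p\,dy<\frac{\rho^{n-p}}K.
\]
If $K_0$ is large enough, \eqref{e.compare} gives $J_{u_j}(y_j,2\rho)\ge c$. We truncate $u_j$ at the levels $\underline{u_j}(y_j,2\rho)$ and $\overline{u_j}(y_j,2\rho)$ and normalize. This gives a Sobolev function $f_j\colon\Omega(x,2r)\to[0,1]$ with
\begin{equation}\label{e.fj}
\int_{\Omega(x,2r)}|\nabla f_j|^p\,dy\le\frac{C\rho^{n-p}}K,
\end{equation}
and sets $A_j^0,A_j^1\subset\Omega(y_j,2\rho)$ of measure at least $a\rho^n$ on which $f_j=0$ and $f_j=1$, respectively.

\smallskip
\textbf{Step 2: Merging the test functions.}
Choose $\sigma_1,\dots,\sigma_m\in\{0,1\}$ independently and uniformly at random, and let
\[
F=\exp\Bigl(\mathrm i\pi\sum_{j=1}^m\sigma_jf_j\Bigr),\qquad
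X_j=\fint_{A_j^0}\fint_{A_j^1}|F(y)-F(z)|\,dz\,dy.
\]
If $y\in A_j^0$ and $z\in A_j^1$, then changing $\sigma_j$ changes the sign of $F(y)/F(z)$. Since $|1-\zeta|+|1+\zeta|\ge2$ for every complex $\zeta$, the expectation of $X_j$ is at least $1$. As $X_j\le2$, we have $X_j\ge1/2$ with probability at least $1/3$.

Fix an outcome in which $X_j\ge1/2$ for at least $m/3$ indices. Then either the real or the imaginary part of $F$, which we call $f$, satisfies
\begin{equation}\label{e.oscillates}
\fint_{A_j^0}\fint_{A_j^1}|f(y)-f(z)|\,dz\,dy\ge\frac14
\end{equation}
for at least $m/6$ indices $j$. We have $|f|\le1$. By \eqref{e.fj} and the choice of $K$,
\begin{equation}\label{e.f}
\int_{\Omega(x,2r)}|\nabla f|^p\,dy\le\frac{Cm^p\rho^{n-p}}K\le C\rho^{n-p}.
\end{equation}

\smallskip
\textbf{Step 3: Counting.}
Let $u=\eta f\in W^{1,p}(\Omega)$, where $0\le\eta\le1$ is $C/r$-Lipschitz, equals $1$ in $B(x,3r/2)$, and has compact support in $B(x,2r)$. Then
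\[
g_u\le\bigl(Cr^{-1}+|\nabla f|\bigr)\mathbf 1_{\Omega(x,2r)}.
\]
Suppose that $j$ satisfies \eqref{e.oscillates} and $z\in\Omega(y_j,\rho)$. The set $\Omega(z,3\rho)$ contains $A_j^0\cup A_j^1$, where $u=f$, and therefore $\cN u(z)\ge c/\rho$. The sets $\Omega(y_j,\rho)$ are disjoint.

We apply \eqref{e.phi} with $t=1/\rho$. The function $\Phi_t$ is increasing, $\Phi_t(2\tau)\le C\Phi_t(\tau)$, and $\Phi_t(\tau)\le\tau^p$. Hence, by \eqref{e.f},
\[
m\rho^{n-p}\le C\int_\Omega\Phi_t(\cN u)\,dy\le Cr^n\Phi_t(1/r)+C\rho^{n-p}
=Cr^{n-p}\delta^\eps+C\rho^{n-p}.
\]
This is \eqref{e.count}.
\end{proof}

\section{Characterization of extension domains}\label{s.char}

By Theorem~\ref{t.self}, only a weak type estimate is needed for the converse.

\begin{lemma}\label{l.suff}
Let $1<p<n$. Assume that \eqref{e.sob} holds and that the $p$-Poincar\'e inequality holds outside dimension $d$ for some $d<n-p$. Then \eqref{e.weak} holds.
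\end{lemma}

\begin{proof}
\textbf{Step 1: Cubes and parameters.}
Let $N\ge4$ be an integer, and let $K$ be given by Definition~\ref{d.outside} for $\delta=1/N$. Consider nested grids of closed cubes, where the cubes of generation $j\ge0$ have diameter $N^{-j}/8$. Let $\cD_j$ consist of the cubes of generation $j$ that meet $\Omega$. For $Q\in\cD_j$ choose $x_Q\in Q\cap\Omega$, and put $r_Q=N^{-j}$ and $B_Q=B(x_Q,r_Q)$. Fix an odd integer $\lambda=\lambda(n)$ such that the concentric cube $Q^*=\lambda Q$ always contains $B_Q$.

Call $Q\in\cD_j$ \emph{good} if $B_Q$ is a $(p,K)$-Poincar\'e ball, and \emph{bad} otherwise. By Definition~\ref{d.outside}, every $Q\in\cD_j$ has at most $C_1N^d$ bad children, where $C_1=C(n)C_0$. Since $d<n-p<n-1$, we can fix $N$ so that
\begin{equation}\label{e.N}
2^pC_1N^{d+p-n}\le\frac12,\qquad n\lambda^{n+1}C_1N^{d+1-n}\le\frac a2.
\end{equation}
From now on constants may depend on $N$ and $K$.

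Fix $u\in W^{1,p}(\Omega)$, and write $G=(Mg_u^p)^{1/p}$ and
\[
J(Q)=J_u(x_Q,r_Q),\qquad
\gamma(Q)=\Bigl(r_Q^{-n}\int_{\Omega(x_Q,(K+\lambda)r_Q)}g_u^p\,dy\Bigr)^{1/p}.
\]
Then $\gamma(Q)\le CG$ in $Q^*$. By \eqref{e.J}, every child $Q'\in\cD_{j+1}$ of $Q$ satisfies
\begin{equation}\label{e.child}
J(Q')\le J(Q)+Cr_Q\gamma(Q).
\end{equation}
By \eqref{e.compare}, all good cubes and all cubes in $\cD_0$ satisfy
\begin{equation}\label{e.good}
J(Q)\le Cr_Q\gamma(Q).
\end{equation}

\smallskip
\textbf{Step 2: Cubes without holes.}
For $Q\in\cD_j$, the cube $Q^*$ consists of $L^n$ cubes of generation $j+1$, where $L=\lambda N$. Call $Q$ \emph{full} if all these small cubes meet $\Omega$. We claim that full cubes also satisfy \eqref{e.good}.

Let $Q$ be full, and identify the small cubes with $\{1,\dots,L\}^n$. At most $b=\lambda^nC_1N^d$ of them are bad. Join each ordered pair by the shortest lattice path that adjusts the coordinates one after another, in order. A given cube lies on at most $nL^{n+1}$ of these paths. Hence there is a starting cube for which at most $nbL$ paths contain a bad cube. Let $V$ be the union of the final cubes of the other paths from this starting cube. By \eqref{e.N},
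\[
|B_Q\setminus V|\le nbL(r_Q/N)^n\le ar_Q^n/2.
\]

For a good small cube $P$, let $c_P$ attain the infimum in $\osc_u(x_P,r_P)$. This oscillation is at most $Cr_Q\gamma(Q)$. If two good small cubes $P$ and $P'$ share a face, then $\Omega(x_P,r_P/2)\subset B_P\cap B_{P'}$, so measure density gives $|c_P-c_{P'}|\le Cr_Q\gamma(Q)$. Summing along the paths, we find $c\in\R$ such that
\[
\int_{\Omega\cap V}|u-c|^p\,dy\le Cr_Q^n\bigl(r_Q\gamma(Q)\bigr)^p.
\]
By \eqref{e.far}, we have $|u-c|\ge J(Q)/2$ on a subset of $\Omega\cap V$ of measure at least $ar_Q^n/2$. This proves the claim.

\smallskip
\textbf{Step 3: Cubes with holes.}
Every family $\mathcal C\subset\bigcup_j\cD_j$ of cubes that are not full satisfies
\begin{equation}\label{e.pack}
\sum_{Q\in\mathcal C}|Q|\le C\Bigl|\bigcup_{Q\in\mathcal C}Q^*\Bigr|.
\end{equation}
Indeed, for $Q\in\mathcal C$ choose a cube of the next generation that lies in $Q^*$ and misses $\Omega$. Let $H_Q$ be the concentric cube of half its side length. Then $|H_Q|\ge c|Q|$, and $cr_Q\le\dist(z,\Omega)\le Cr_Q$ for all $z\in H_Q$. Thus a point lies in $H_Q$ for boundedly many generations, and for boundedly many $Q$ in each generation. This gives \eqref{e.pack}.

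\smallskip
\textbf{Step 4: Summation along chains of bad cubes.}
Call a cube \emph{exceptional} if it is bad, not full, and not in $\cD_0$. All other cubes satisfy \eqref{e.good}. If $x\in\Omega\cap Q$ with $Q\in\cD_j$, and $N^{-j-1}/4<r\le N^{-j}/4$, then $B(x,r)\subset B(x_Q,r_Q/2)$. By \eqref{e.compare}, this radius contributes at most $C(J(Q)/r_Q+\gamma(Q))$ to $\cN u(x)$. The radii $r>1/4$ contribute at most $CG(x)$. Therefore
\begin{equation}\label{e.pointwise}
\cN u\le CG+C\sup_{Q\text{ exceptional}}\frac{J(Q)}{r_Q}\mathbf 1_Q\qquad\text{almost everywhere in }\Omega.
\end{equation}

Let $Q$ be exceptional with $J(Q)>tr_Q$. Denote its successive ancestors by $Q=Q^0\subset Q^1\subset\cdots$, and let $Q^{m+1}$ be the first that is not exceptional. By \eqref{e.child} and \eqref{e.good},
\[
t<\frac{J(Q)}{r_Q}\le C\sum_{i=0}^mN^i\gamma(Q^{i+1}).
\]
Hence $\gamma(Q^{i+1})>ct(2N)^{-i}$ for some $0\le i\le m$. With a smaller $c$, the cube $Q^i$ then belongs to the family $\mathcal C_i$ of exceptional cubes $R$ such that
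\[
R^*\subset\{G>ct(2N)^{-i}\}.
\]
By \eqref{e.pack} and the weak type $(1,1)$ inequality,
\[
\sum_{R\in\mathcal C_i}|R|\le C(2N)^{ip}t^{-p}\int_\Omega g_u^p\,dy.
\]
The cubes reached from a fixed $R$ by passing $i$ times to a bad child have total measure at most $(C_1N^{d-n})^i|R|$. Consequently, the union of all exceptional cubes with $J(Q)>tr_Q$ has measure at most
\[
Ct^{-p}\sum_{i=0}^\infty\bigl(2^pC_1N^{d+p-n}\bigr)^i\int_\Omega g_u^p\,dy.
\]
The series converges by \eqref{e.N}. In view of \eqref{e.pointwise}, this proves \eqref{e.weak}.
\end{proof}

We can now prove the characterization.

\begin{theorem}\label{t.main}
Let $1<p<n$ and let $\Omega\subset\R^n$ be a domain. Then $\Omega$ is a $W^{1,p}$-extension domain if and only if
\begin{itemize}
\item[(i)] the Sobolev embedding \eqref{e.sob} holds, and
\item[(ii)] the $p$-Poincar\'e inequality holds in $\Omega$ outside dimension $d$ for some $0\le d<n-p$.
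\end{itemize}
\end{theorem}

\begin{proof}
The necessity is Lemma~\ref{l.nec}. Conversely, (i) implies \eqref{e.density} by Lemma~\ref{l.small}, and (i) and (ii) imply \eqref{e.weak} by Lemma~\ref{l.suff}. Theorem~\ref{t.self} improves this to \eqref{e.strong}, and Lemma~\ref{l.ext} completes the proof.
\end{proof}

\section{Applications}\label{s.appl}

We first compare condition (ii) with a condition on separating sets. For $s>0$, the Hausdorff content $\cH^s_\infty(S)$ is the infimum of $\sum_ir_i^s$ over all countable covers of $S$ by balls of radii $r_i$.

\begin{definition}
Let $x\in\Omega$, $s>0$ and $K\ge1$. The ball $B(x,r)$ is \emph{$(s,K)$-isoperimetric} if
\begin{equation}\label{e.iso}
\min\bigl\{|\Omega(x,r)\cap U|,\,|\Omega(x,r)\setminus U|\bigr\}\le Kr^{n-s}\,\cH^s_\infty\bigl(\Omega(x,Kr)\cap\partial U\bigr)
\end{equation}
for every open set $U\subset\R^n$. It is \emph{$K$-quasiconvex} if any two points of $\Omega(x,r)$ can be joined in $\Omega$ by a curve of length at most $Kr$. We say that $\Omega$ is \emph{$s$-isoperimetric}, or \emph{quasiconvex}, \emph{outside dimension $d$} if Definition~\ref{d.outside} holds with the respective balls in place of Poincar\'e balls.
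\end{definition}

Suppose that one of these properties of $B(x,2r)$ implies another for $B(x,r)$ whenever $r\le1/2$, with a change in $K$ that is independent of the ball. If the first property holds outside dimension $d$, then so does the second, as one sees by replacing $\delta$ with $2\delta$.

\begin{lemma}\label{l.iso}
Let $1<p<n$ and $d\ge0$.
\begin{itemize}
\item[(a)] If the $p$-Poincar\'e inequality holds outside dimension $d$, then $\Omega$ is $(n-p)$-isoperimetric outside dimension $d$.
\item[(b)] If \eqref{e.sob} holds and $\Omega$ is $s$-isoperimetric outside dimension $d$ for some $s>n-p$, then the $p$-Poincar\'e inequality holds outside dimension $d$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $B(x,r)$ be a $(p,K)$-Poincar\'e ball, let $U$ be open, and let $m$ be the left-hand side of \eqref{e.iso}. Cover $\Omega(x,Kr)\cap\partial U$ by balls $B_i$ of radii $r_i$ with $\Sigma=\sum_ir_i^{n-p}<\infty$. It suffices to show that $m\le CKr^p\Sigma$. This is clear if some $r_i>r$.

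Otherwise, let $\varphi=\sup_i(1-\dist(\cdot,B_i)/r_i)_+$. Then $\int|\nabla\varphi|^p\,dy\le C\Sigma$ and $|\{\varphi>0\}|\le Cr^p\Sigma$. The function $u=(1-\varphi)\mathbf 1_U$ vanishes near $\Omega(x,Kr)\cap\partial U$, so it belongs to $W^{1,p}(\Omega(x,Kr))$. In $\Omega(x,r)$ it takes each of the values $0$ and $1$ on a set of measure at least $m-Cr^p\Sigma$. Thus \eqref{e.poinc} gives $m-Cr^p\Sigma\le CKr^p\Sigma$.

(b) Let $B(x,r)$ be $(s,K)$-isoperimetric with $r\le1$, and put $D=\Omega(x,(K+1)r)$. By \eqref{e.compare} and the density of smooth functions, it suffices to prove
\begin{equation}\label{e.goal}
J_u(x,r)^p\le Cr^{p-n}\int_D|\nabla u|^p\,dy
\end{equation}
for $u\in C^\infty(D)\cap W^{1,p}(D)$, where $C$ may depend on $K$. Assume that $J_u(x,r)>0$. Divide $(\underline u(x,r),\overline u(x,r))$ into $\lceil|B(0,K+1)|/a\rceil$ equal intervals. One of them, say $(t-\tau,t+\tau)$, has a preimage in $D$ of measure at most $ar^n$. Let
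\[
f=(\tau-|u-t|)_+,\qquad S=\Omega(x,Kr)\cap\{u=t\}.
\]
For $y\in S$ we have $\overline f(y,r)\le0$, while $\overline f(y,\rho)\to f(y)=\tau$ as $\rho\to0$ by continuity. Iterating \eqref{e.max} gives
\[
\tau\le C\sum_{j=0}^\infty e_u(y,2^{-j}r).
\]
Since $s-n+p>0$, some radius $\rho=2^{-j}r$ satisfies $e_u(y,\rho)^p\ge c\tau^p(\rho/r)^{s-n+p}$. Equivalently,
\[
\rho^s\le C\tau^{-p}r^{s-n+p}\int_{\Omega(y,\rho)}|\nabla u|^p\,dz.
\]
The $5r$-covering lemma now yields
\[
\cH^s_\infty(S)\le C\tau^{-p}r^{s-n+p}\int_D|\nabla u|^p\,dz.
\]
For $U=\{z\in D:u(z)>t\}$, the left-hand side of \eqref{e.iso} is at least $ar^n$, and $\Omega(x,Kr)\cap\partial U\subset S$. Since $J_u(x,r)\le C\tau$, we obtain \eqref{e.goal}.
\end{proof}

\begin{theorem}\label{t.improve}
Let $1<p<n$ and let $\Omega\subset\R^n$ be a $W^{1,p}$-extension domain. Then there is $\eps=\eps(n,p,C_{\mathrm E})>0$ such that $\Omega$ is a $W^{1,q}$-extension domain for all $p\le q<p+\eps$.
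\end{theorem}

\begin{proof}
Let $d<n-p$ be given by Lemma~\ref{l.nec}, and let $p<q<n-d$. Put $\beta=q^*/p^*$. Suppose that $u\in W^{1,q}(\Omega)$ is bounded and vanishes outside a set of finite measure. Then \eqref{e.sob} for $|u|^\beta$ and H\"older's inequality give
\[
\|u\|_{L^{q^*}(\Omega)}^\beta\le C\|u\|_{L^{q^*}(\Omega)}^{\beta-1}\|g_u\|_{L^q(\Omega)}.
\]
By truncation, the Sobolev embedding holds with exponent $q$. By Lemma~\ref{l.iso}(a), $\Omega$ is $s$-isoperimetric outside dimension $d$ with $s=n-p>n-q$. By part (b), the $q$-Poincar\'e inequality holds outside dimension $d$. Since $d<n-q$, Theorem~\ref{t.main} applies.
\end{proof}

Write $d_\Omega(x)=\dist(x,\R^n\setminus\Omega)$. A bounded domain is a \emph{John domain} if there are $x_0\in\Omega$ and $c>0$ such that every point can be joined to $x_0$ by a curve $\gamma$ in $\Omega$, parametrized by arc length from that point, with $d_\Omega(\gamma(t))\ge ct$. John domains satisfy \eqref{e.sob} for all $1<p<n$; see \cite{Ha}.

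\begin{theorem}\label{t.john}
Let $\Omega\subset\R^n$ be a John domain. Let $\mathcal E$ be the set of $p\in(1,n)$ for which $\Omega$ is a $W^{1,p}$-extension domain. Let $\mathcal G$ be the open set of $p\in(1,n)$ for which $\Omega$ is $s$-isoperimetric outside dimension $d$ for some $d<n-p<s$. Then $\mathcal G\subset\mathcal E$, and every point of $\mathcal E\setminus\mathcal G$ is the left endpoint of a component of $\mathcal G$. In particular, $\mathcal E\setminus\mathcal G$ is countable.
\end{theorem}

\begin{proof}
The inclusion follows from Lemma~\ref{l.iso}(b) and Theorem~\ref{t.main}. If $p\in\mathcal E$, then Lemmas~\ref{l.nec} and~\ref{l.iso}(a) show that $(p,n-d)\subset\mathcal G$ for some $d<n-p$.
\end{proof}

\begin{remark}
For $1<p<n$, Koskela \cite{K2} constructed a compact subset of a hyperplane that is removable for $W^{1,p}$ but not for $W^{1,q}$ with any $q<p$. Its complement in a large ball is a John domain with $p\in\mathcal E$ and $\mathcal E\cap(1,p)=\emptyset$. Thus the endpoints in Theorem~\ref{t.john} do occur, and Theorem~\ref{t.improve} has no counterpart for smaller exponents.
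\end{remark}

A bounded domain is \emph{Gromov hyperbolic} if it is a Gromov hyperbolic space in the quasihyperbolic metric $|dx|/d_\Omega(x)$. This class contains the bounded simply connected planar domains and the bounded quasiconformal images of uniform domains \cite{BHK}. We need two known results about such a domain.

First, by \cite{BB,BHK}, there is $C$ such that every quasihyperbolic geodesic $\gamma$ and every curve $\alpha$ in $\Omega$ with the same endpoints satisfy
\begin{equation}\label{e.GH}
\len(\gamma)\le C\len(\alpha),\qquad \dist(z,\alpha)\le Cd_\Omega(z)\quad\text{for all }z\in\gamma.
\end{equation}
Second, the latter inequality implies the separation property of Buckley and Koskela \cite{BK1}. By their theorem, $\Omega$ is then a John domain provided that the Sobolev--Poincar\'e inequality $\inf_c\|u-c\|_{L^{p^*}(\Omega)}\le C\|\nabla u\|_{L^p(\Omega)}$ holds for some $1\le p<n$.

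\begin{theorem}\label{t.hyp}
Let $1<p<n$ and let $\Omega\subset\R^n$ be a bounded Gromov hyperbolic domain. Then $\Omega$ is a $W^{1,p}$-extension domain if and only if it is a John domain and is quasiconvex outside dimension $d$ for some $d<n-p$.
\end{theorem}

\begin{proof}
A bounded extension domain satisfies the Sobolev--Poincar\'e inequality, by \eqref{e.sob} and Rellich's theorem. Hence in both directions we may assume that $\Omega$ is a John domain. By Theorem~\ref{t.main}, it remains to compare Poincar\'e balls with quasiconvex balls. Constants may now depend on $\Omega$.

Let $0<r\le1$ and $y\in\Omega$. Let $y'$ be the point at arc length $r/2$ on the John curve from $y$, or let $y'=x_0$ if the curve is shorter. For a fixed small $c>0$, we have $d_\Omega\ge2cr$ on the part of the curve from $y'$ to $x_0$. Put $B_y=B(y',cr)$. Each point of $B_y$ is joined to $y$ in $\Omega$ by a curve shorter than $r$. The usual chain of balls along the John curve (see \cite{Ha}) gives, for smooth $u$,
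\begin{equation}\label{e.riesz}
|u(y)-u_{B_y}|\le C\int_{\Omega(y,r)}\frac{|\nabla u(z)|}{|y-z|^{n-1}}\,dz.
\end{equation}

Suppose that $B(x,2r)$ is a $(p,K)$-Poincar\'e ball, and let $y,z\in\Omega(x,r)$. Let $\ell$ be the inner length distance of $\Omega$, and put $u=\min\{\ell(y,\cdot),\ell(y,z)\}$. Then $|\nabla u|\le1$, $u\le r$ in $B_y$, and $u\ge\ell(y,z)-r$ in $B_z$. Both balls lie in $\Omega(x,2r)$, so \eqref{e.poinc} gives $\ell(y,z)\le C(K)r$. Thus $B(x,r)$ is $K'$-quasiconvex, with $K'$ independent of the ball.

Conversely, suppose that $B(x,r)$ is $K$-quasiconvex, and let $y\in\Omega(x,r)$. The points $x'$ and $y'$ are joined by a curve of length at most $(K+1)r$. They are also joined, through $x_0$, by a curve on which $d_\Omega\ge2cr$. We apply the two inequalities in \eqref{e.GH} to these two curves, respectively. It follows that a quasihyperbolic geodesic from $x'$ to $y'$ has length at most $C(K+1)r$ and stays at distance at least $c'r$ from $\partial\Omega$. A chain of at most $C(K)$ balls along it gives
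\[
|u_{B_y}-u_{B_x}|\le C(K)r^{1-n}\int_{\Omega(x,C(K)r)}|\nabla u|\,dz.
\]
We add \eqref{e.riesz}, raise to the power $p$, and integrate over $y\in\Omega(x,r)$. The inequalities of Young and H\"older then give \eqref{e.poinc} on $B(x,r)$, with a constant $K'$ independent of the ball. This holds for smooth functions, and hence for all Sobolev functions by density.
\end{proof}

\begin{remark}
Let $\Omega$ be a Gromov hyperbolic John domain, and let $d(\Omega)$ be the infimum of the numbers $d$ such that $\Omega$ is quasiconvex outside dimension $d$. This number does not depend on $p$. By Theorem~\ref{t.hyp}, the extension exponents of $\Omega$ in $(1,n)$ are exactly those with $p<n-d(\Omega)$.
\end{remark}

\end{document}
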